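\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\begin{center}
\Large{The Diophantine equation $aX^{2n}-bY^{2}=c$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

Abstract.
By a Thue--Siegel argument in several variables, we show that each of the equations $aX^{2n}-bY^2=\pm1$, $n\ge2$, has at most two solutions in positive integers once $\max(a,b,n)$ exceeds an effectively computable absolute constant. The bound two is attained infinitely often for every $n$. For an arbitrary nonzero right-hand side $c$ with $\omega(c)$ distinct prime factors, there are at most $\omega(c)+2$ large solutions, and the total number of solutions is bounded in terms of $\omega(c)$ alone.

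\section{Introduction}

Let $a$ and $b$ be positive integers. Ljunggren \cite{Lj1}, \cite{Lj2} proved that $aX^4-bY^2=-1$ has at most two solutions in positive integers. The equation $aX^4-bY^2=1$ resisted much longer. Bennett and Walsh \cite{BW} treated the case of square $a$, and Akhtari \cite{Ak} obtained the bound two in general, confirming a conjecture of Walsh. Another result of this kind is Bennett's theorem \cite{Be} that $|aX^n-bY^n|=1$ has at most one positive solution when $n\ge3$.

Among the equations $aX^m-bY^n=1$ whose exponents have a common factor, these theorems leave out, besides the conics, only
\begin{equation}\label{main}
aX^{2n}-bY^2=c
\end{equation}
with $c=\pm1$ and $n\geq3$ odd. Here one is looking for $n$th powers in a binary recurrence sequence. Peth\H{o} \cite{Pe} and Shorey and Stewart \cite{SS} showed that a given such sequence contains finitely many perfect powers, but their bounds depend on the sequence. Gheisari \cite{Gh} has recently found uniform restrictions on the indices at which powers can occur. The classical reduction to Thue equations produces a number of equations that grows with $n$, and we know of no earlier bound for the number of solutions that is independent of $a$, $b$ and $n$. We will obtain such a bound, and the best possible one with finitely many exceptions.

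\begin{thm}\label{T1}
There is an effectively computable absolute constant $C_0$ with the following property. If $a,b\ge1$, $n\ge2$, $c\in\{1,-1\}$ and $\max(a,b,n)>C_0$, then equation (\ref{main}) has at most two solutions in positive integers $(X,Y)$.
\end{thm}

For each $n$ and each sign, infinitely many pairs $(a,b)$ give two solutions (see Section \ref{S2}). Together with Bennett's theorem, Theorem \ref{T1} yields

\begin{cor}\label{C1}
For all but finitely many quadruples $(a,b,m,n)$ of positive integers with $\gcd(m,n)>1$ and $(m,n)\ne(2,2)$, the equation $aX^m-bY^n=1$ has at most two solutions in positive integers. The exceptions are effectively bounded.
\end{cor}

The number two is the first case of a bound valid for every right-hand side. We write $\omega(c)$ for the number of distinct primes dividing $c$.

\begin{thm}\label{T2}
Let $a,b\ge1$, $n\ge2$ and $c\ne0$ be integers. There is an effectively computable $K$, depending only on $\omega(c)$, such that equation (\ref{main}) has
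\begin{itemize}
\item[(i)] at most $\omega(c)+2$ solutions in positive integers with $aX^{2n}>(n|c|)^K$;
\item[(ii)] at most $K$ solutions in positive integers altogether.
\end{itemize}
\end{thm}

Part (i) is of interest already for quartic curves. For $n=2$, $b=1$ and suitable $a$ and $c$, Walsh \cite{Wa} bounded the number of large solutions by $48\cdot2^{\omega(c)}$, with a threshold involving the fundamental unit of $\Z[\sqrt a]$. Akhtari \cite{Ak2} counted all solutions in that setting, with a bound or a hypothesis involving the same unit. Part (ii) is a case of the next result.

\begin{thm}\label{T3}
Let $F$ be a number field, $S$ a set of $s$ places of $F$ containing the archimedean ones, $\kappa\in F^*$ and $n\ge2$. The number of $u\in\mathcal O_S^*$ with
$$
1-u\in\kappa\,\mathcal O_S^*\,F^{*n}
$$
is at most an effectively computable constant depending only on $s$.
\end{thm}

Without the factor $F^{*n}$, this is Evertse's theorem \cite{Ev1} on the $S$-unit equation. The point here is that the bound does not depend on $n$.

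\begin{cor}\label{C2}
Let $\mu_1,\mu_2$ be the roots of $Z^2-PZ+Q\in\Z[Z]$, where $Q\neq0$ and $\mu_1/\mu_2$ is not a root of unity. For $\kappa\in\Q^*$ and $n\ge2$, the number of $k\ge1$ with $(\mu_1^k-\mu_2^k)/(\mu_1-\mu_2)\in\kappa\,\Q^{*n}$ is bounded in terms of $\omega(Q)$ alone.
\end{cor}

We have not computed $C_0$, and we do not eliminate the finitely many triples left by Theorem \ref{T1}; for them we have only Theorem \ref{T2}(ii). Nor do we decide when a second solution exists, which is open even for $n=2$ (see \cite{Wa2}).

In the hypergeometric method of Thue and Siegel, as used in \cite{Ak} and \cite{Be}, one compares two solutions through Pad\'e approximants to a binomial function. We will compare several solutions at once, through approximants to a product of binomial functions in different variables. The product formula is applied as in Bombieri's form of Runge's method \cite{Bo}. Power series at points with $S$-unit coordinates were studied by Corvaja and Zannier \cite{CZ} by means of the Subspace Theorem, for coordinates of comparable height. We need an effective statement with no such restriction, and obtain it from Faltings' product theorem \cite{Fa} in the explicit form due to Evertse \cite{Ev2}.

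\section{A Multiplicative Problem}\label{S2}

We first exhibit equations with two solutions. If $z>1$, $z\equiv1\pmod 4$ and $t=(z^n-1)/4$, then $(t+1)X^{2n}-tY^2=1$ has the solutions $(1,1)$ and $(z,4t+3)$. If $z>0$ is even and $t=z^n/2$, then $(t^2-1)X^{2n}-Y^2=-1$ has the solutions $(1,t)$ and $(z,2t^2-1)$.

To a positive solution of (\ref{main}) we attach the real numbers
$$
\alpha=X^n\sqrt a+Y\sqrt b,\qquad \bar\alpha=X^n\sqrt a-Y\sqrt b=c/\alpha,\qquad x=|c|/\alpha^2 .
$$
The number $x$ lies in $\Q(\sqrt{ab})$ and determines the solution. With $\zeta=-c/|c|$, we have
\begin{equation}\label{one}
1-\zeta x=1+\frac{c}{\alpha^2}=\frac{2\sqrt a\,X^n}{\alpha}.
\end{equation}
For solutions $(X_1,Y_1),(X_2,Y_2),\dots$ it follows that
\begin{equation}\label{quot}
1-\zeta x_i=(1-\zeta x_1)\,\frac{\alpha_1}{\alpha_i}\left(\frac{X_i}{X_1}\right)^n .
\end{equation}
Here $\alpha_1/\alpha_i=\alpha_1\bar\alpha_i/c$ lies in $\Q(\sqrt{ab})$ and is a unit outside the primes dividing $c$. If there are many solutions, the numbers $1-\zeta x_i$ are therefore multiplicatively dependent modulo $p$th powers, for each prime $p\mid n$. Our task is to limit such dependence.

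Let $F$ be any number field. We use the absolute values $\|\cdot\|_v=|\cdot|_v^{[F_v:\Q_v]/[F:\Q]}$, which satisfy the triangle inequality and the product formula. The absolute logarithmic height of $x\in F^*$ is
$$
h(x)=\sum_v\log^+\|x\|_v=\frac12\sum_v\bigl|\log\|x\|_v\bigr|.
$$
The height of a finite family $\mathcal A\subset F$ is $\sum_v\max_{z\in\mathcal A}\log^+\|z\|_v$. The height $h(W)$ of a nonzero polynomial is the projective height of its coefficients.

A \emph{profile} is a family of real numbers $\tau_v$, indexed by the places of $F$ and almost all zero, whose positive members sum to $1$ and whose negative members sum to $-1$. Given a profile, put
$$
T=\{v:\tau_v>0\},\qquad \ell(x)=-\sum_{v\in T}\log\|x\|_v,\qquad
\Delta(x)=\sum_v\bigl|\log\|x\|_v+\tau_v\ell(x)\bigr| .
$$
Thus $\Delta(x)$ measures how far the zeros and poles of $x$ are from being distributed according to the profile. The map $\ell$ is a homomorphism, and we have $\Delta(xx')\le\Delta(x)+\Delta(x')$, $\Delta(1/x)=\Delta(x)$ and
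\begin{equation}\label{hl}
|\ell(x)|\le h(x)\le|\ell(x)|+\Delta(x).
\end{equation}

\begin{prop}\label{P}
For each positive integer $r$ there is an effectively computable $\eta=\eta(r)\in(0,1)$ with the following property. Let $F$ be a number field with a profile for which $|T|\le r$. Let $\Gamma$ be a torsion-free subgroup of $F^*$, let $\zeta\in F$ be a root of unity, and let $p$ be a prime. Suppose that $x_1,\dots,x_r$ are distinct elements of $\Gamma$ with
\begin{equation}\label{hyp}
\Delta(x_i)+\log p\le\eta\,\ell(x_i)\qquad(1\le i\le r).
\end{equation}
Then the vector space
$$
V=\Bigl\{(e_1,\dots,e_r)\in(\Z/p\Z)^r:\ \prod_i(1-\zeta x_i)^{e_i}\in F^{*p}\Bigr\}
$$
has dimension at most $|T|$. If $T$ consists of a single real place, then $V=0$.
\end{prop}

No assumption is made on the relative sizes of the $\ell(x_i)$. The proof occupies Sections \ref{S3}--\ref{S7}, throughout which we suppose that (\ref{hyp}) holds and that one of the conclusions fails.

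\section{Reduction To A Product Of Binomial Series}\label{S3}

Put
$$
\delta=\frac1{4r},\qquad T_0=\Bigl\{v\in T:\tau_v\ge\frac{\delta}{4r}\Bigr\},
$$
so that
\begin{equation}\label{T0}
\sum_{v\in T_0}\tau_v\ge1-\delta/4 .
\end{equation}
For $0\le e\le p$, the number $\binom{e/p}{t}$ has absolute value at most $1$ and denominator dividing $p^{2t}$. For $v\in T_0$ and $\eta<\delta/(8r)$, inequality (\ref{hyp}) gives $p^2\|x_i\|_v<1$. Hence
$$
\rho_{i,v}=\sum_{t\ge0}\binom{1/p}{t}(-\zeta x_i)^t
$$
converges in $F_v$ to a $p$th root of $1-\zeta x_i$.

\begin{lemma}\label{rel}
After renumbering the $x_i$, there are an integer $k$ with $1\le k\le r$, integers $e_1,\dots,e_k\in[1,p-1]$ and an element $w\in F$ such that
\begin{equation}\label{w}
w=\prod_{i=1}^k\rho_{i,v}^{\,e_i}\quad\text{in }F_v,\text{ for every }v\in T_0 .
\end{equation}
\end{lemma}

\begin{proof}
Represent each $e\in V$ by integers in $[0,p-1]$, and choose $w_e\in F$ with $w_e^p=\prod(1-\zeta x_i)^{e_i}$. For $v\in T_0$, the quotient $w_e/\prod\rho_{i,v}^{e_i}$ is a $p$th root of unity in $F_v$. If $T$ is a single real place, take any $e\ne0$ and $w=\pm w_e$. If $\dim V>|T|$, two distinct vectors $e,e'$ give the same quotients at all $v\in T_0$. Then $w_e/w_{e'}=\prod\rho_{i,v}^{e_i-e_i'}$ at all these places, and we multiply by $1-\zeta x_i$ for each $i$ with $e_i<e_i'$. In both cases we discard the $x_i$ whose exponent is zero.
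\end{proof}

The $x_i$ may satisfy multiplicative relations, exactly or up to factors of small height. To allow for this, we express them in other coordinates. For an integer vector $\mm$, let $|\mm|$ be the sum of the absolute values of its entries. A \emph{coordinate system of type $(N,\eta)$} consists of
\begin{itemize}
\item elements $y_1,\dots,y_q\in\Gamma$, with $q\le r$;
\item a partition of $\{1,\dots,q\}$ into nonempty \emph{blocks} $I_1,\dots,I_g$, with real \emph{scales} $0<\lambda_1\le\dots\le\lambda_g$;
\item a surjection $i\mapsto\beta(i)$ from $\{1,\dots,k\}$ to $\{1,\dots,g\}$, and expressions $x_i=\theta_i\,y^{\mm_i}$, where $\theta_i\in\Gamma$ and $\mm_i\in\Z^q$ is supported on $I_{\beta(i)}$.
\end{itemize}
These are required to satisfy
\begin{equation}\label{c1}
N^{-1}\lambda_{\beta(i)}\le\ell(x_i)\le N\lambda_{\beta(i)},\qquad|\mm_i|\le N,
\end{equation}
\begin{equation}\label{c2}
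h(\theta_i)\le\eta\lambda_{\beta(i)},\qquad\Delta(y_\nu)\le\eta\lambda_\beta\ \ (\nu\in I_\beta),\qquad\log p\le\eta\lambda_1 .
\end{equation}
The \emph{length} of the system is $q+g$. Ordering the $x_i$ by $\ell(x_i)$ and taking $y_i=x_i$, $I_i=\{i\}$, $\lambda_i=\ell(x_i)$, we get a system of type $(1,\eta)$ and length $2k$. We will show that every system with small enough $\eta$ can be shortened.

In Sections \ref{S4}--\ref{S6} we fix a system of type $(N,\eta)$. \emph{Implied constants are effective and depend only on $r$ and $N$. We take $\eta$ sufficiently small in terms of $r$ and $N$. The parameter $D$ will be sufficiently large in terms of all the data, including $F$ and $\eta$.} In particular, a quantity that is independent of $D$, or grows like $\log D$, is $O(\eta D)$. Note also that $1\ll\eta\lambda_1$ by (\ref{c2}).

\section{Pad\'e Approximation In Several Variables}\label{S4}

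Write $\ell(\mm)$ for $\ell(y^{\mm})$. By (\ref{hl}), (\ref{c1}) and (\ref{c2}),
\begin{equation}\label{sizes}
\lambda_{\beta(i)}\ll\ell(\mm_i)\ll\lambda_{\beta(i)},\qquad h(x_i)\ll\lambda_{\beta(i)} ,
\end{equation}
and $\ell(\mm_i)$ is positive. For $\bt\in\Z_{\ge0}^k$ put $\mm(\bt)=\sum t_i\mm_i$. Let $M$ be the monoid of all such vectors, and let $M(D)$ be the finite set of $\mm\in M$ with $\ell(\mm)\le D$. The size of $M(D)$ grows at most polynomially in $D$. From (\ref{c1}), (\ref{c2}) and (\ref{sizes}) we obtain
\begin{equation}\label{m1}
|\mm|+\Delta(y^{\mm})\ll\eta\,\ell(\mm)\qquad(\mm\in M),
\end{equation}
and the entries of any $\mm\in M(D)$ satisfy
\begin{equation}\label{m2}
|m_\nu|\ll D/\lambda_\beta\qquad(\nu\in I_\beta).
\end{equation}

Writing each $t_i$ as $2\lfloor t_i/2\rfloor$ plus $0$ or $1$, we see that $|M(2D)|\le2^r|M(D)|$. Since $(1+\delta)^{2r}<2$ and $(3/2)^{2r}>2^r$, there are arbitrarily large $D$ for which
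\begin{equation}\label{goodD}
|M((1+\delta)D)|\le\tfrac32|M(D)| .
\end{equation}
From now on $D$ is such a number.

In the ring of formal series in $Y_1,\dots,Y_q$ with exponents in $M$, consider
$$
\Phi=\prod_{i=1}^k(1-\zeta\theta_iY^{\mm_i})^{e_i/p}=\sum_{\bt}\varphi_{\bt}Y^{\mm(\bt)},\qquad
\varphi_{\bt}=\prod_{i=1}^k\binom{e_i/p}{t_i}(-\zeta\theta_i)^{t_i}.
$$
Since $2\log p+h(\theta_i)\ll\eta\,\ell(\mm_i)$, at every place we have
\begin{equation}\label{phi}
\log^+\|\varphi_{\bt}\|_v\ll\eta\,\ell(\mm(\bt)).
\end{equation}

\begin{lemma}\label{pade}
There are nonzero Laurent polynomials $A$ and $B$ over $F$, with exponents in $M(D)$, such that
\begin{itemize}
\item[(i)] $A+B\Phi$ has no term with exponent in $M((1+\delta)D)$;
\item[(ii)] the family of all coefficients of $A$ and $B$ has height $O(\eta D)$.
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{goodD}), condition (i) is a system of at most $\frac32|M(D)|$ homogeneous linear equations in $2|M(D)|$ unknowns. Its coefficients are $0$, $1$, or sums of polynomially many $\varphi_{\bt}$ with $\ell(\mm(\bt))\le2D$. The family of these $\varphi_{\bt}$ has height at most
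$$
\sum_i\frac{2D}{\ell(\mm_i)}\bigl(2\log p+h(\theta_i)\bigr)\ll\eta D .
$$
Siegel's lemma over $F$ \cite{BV} gives a nonzero solution of projective height $O(\eta D)$; the contribution of the discriminant of $F$ is independent of $D$. Scaling one coordinate to $1$ gives (ii). If $B=0$, then (i) forces $A=0$. If $A=0$ and $B\ne0$, the terms of $B$ on which $\ell$ is least survive in $B\Phi$, contrary to (i). So both are nonzero.
\end{proof}

\section{Some Vanishing Algebraic Numbers}\label{S5}

We now expand about the point $y$. For a Laurent polynomial $W$, let $W^*\in F[[Z_1,\dots,Z_q]]$ be the result of substituting $Y_\nu=y_\nu(1+Z_\nu)$. Put
$$
E_i=(1+Z)^{\mm_i}-1,\qquad\gamma_i=\frac{-\zeta x_i}{1-\zeta x_i},\qquad
\Phi^*=w\prod_{i=1}^k(1+\gamma_iE_i)^{e_i/p}.
$$
Since $w\in F$, the series $\Phi^*$ has coefficients in $F$. Moreover,
\begin{equation}\label{f}
(\Phi^*)^p=f^*,\qquad\text{where}\quad f=\prod_{i=1}^k(1-\zeta\theta_iY^{\mm_i})^{e_i}.
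\end{equation}
Define $\xi_{\jj}\in F$ by
$$
R=A^*+B^*\Phi^*=\sum_{\jj}\xi_{\jj}Z^{\jj}.
$$
Let $|\jj|_\beta=\sum_{\nu\in I_\beta}j_\nu$, and call $\sum_\beta\lambda_\beta|\jj|_\beta$ the \emph{weight} of $\jj$.

\begin{lemma}\label{van}
There is an effective $\sigma\in(0,1)$, depending only on $r$ and $N$, such that $\xi_{\jj}=0$ whenever $\jj$ has weight at most $\sigma D$.
\end{lemma}

\begin{proof}
Let $0<\sigma<1$ and let $\jj$ have weight at most $\sigma D$. Then $|\jj|\le D/\lambda_1\ll\eta D$. Suppose that $\xi_{\jj}\neq0$. We estimate it in two ways, with constants independent of $\sigma$.

By its definition, $\xi_{\jj}$ is a sum of polynomially many terms. Each is the product of a monomial $y^{\mm}$ with $\mm\in M(D)$, a coefficient of $A$ or $B$, a factor $1$ or $w$, and a number
$$
J\prod_{i=1}^k\binom{e_i/p}{t_i}\gamma_i^{t_i},
$$
where $J$ is the coefficient of $Z^{\jj}$ in $(1+Z)^{\mm}\prod E_i^{t_i}$. The series $E_i$ has no constant term and involves only the variables of $I_{\beta(i)}$. Hence only exponents $t_i\le\sigma D/\lambda_{\beta(i)}$ occur. The number $J$ is a rational integer, and Cauchy's inequality on $|Z_\nu|=1/2$ gives
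$$
|J|\le2^{|\jj|+|\mm|+(N+1)|\bt|}=e^{O(\eta D)}.
$$
Also $h(\gamma_i)\le h(x_i)+\log2\ll\lambda_{\beta(i)}$. The family of all the factors other than the $y^{\mm}$ therefore has height $O((\eta+\sigma)D)$. As for $y^{\mm}$, we have $0\le\ell(\mm)\le D$ and
$$
\log\|y^{\mm}\|_v=-\tau_v\ell(\mm)+\sum_\nu m_\nu\bigl(\log\|y_\nu\|_v+\tau_v\ell(y_\nu)\bigr).
$$
If we maximize the absolute value of the last sum over $M(D)$ and then sum over $v$, we get $O(\eta D)$, by (\ref{m2}) and (\ref{c2}). Consequently, at all places,
\begin{equation}\label{est1}
\log\|\xi_{\jj}\|_v\le\max(0,-\tau_v)D+\mathcal E_v,\qquad\mathcal E_v\ge0,\quad\sum_v\mathcal E_v\ll(\eta+\sigma)D .
\end{equation}

Now let $v\in T_0$. Re-expanding the binomial series at $-\zeta x_i$, we have
$$
\sum_{t\ge0}\binom{e_i/p}{t}(-\zeta x_i)^t(1+E_i)^t=\rho_{i,v}^{\,e_i}(1+\gamma_iE_i)^{e_i/p},
$$
with coefficientwise absolute convergence in $F_v$. By (\ref{w}), the product of these identities reads
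$$
\Phi^*=\sum_{\bt}\varphi_{\bt}\,y^{\mm(\bt)}(1+Z)^{\mm(\bt)}.
$$
Let $B_{\mm}$ denote the coefficients of $B$. Lemma \ref{pade}(i) now gives
$$
\xi_{\jj}=\sum B_{\mm}\,\varphi_{\bt}\,y^{\nn}\prod_\nu\binom{n_\nu}{j_\nu},\qquad\nn=\mm+\mm(\bt),
$$
where the sum is over $\mm\in M(D)$ and $\bt$ with $\ell(\nn)>(1+\delta)D$. The product of binomial coefficients is an integer of absolute value at most $2^{|\nn|+|\jj|}$. By (\ref{m1}), (\ref{phi}) and Lemma \ref{pade}(ii), there is $C\ll1$ such that $\|\cdot\|_v$ of each term is at most
$$
e^{C\eta D-(\tau_v-C\eta)\ell(\nn)}\le e^{C\eta D-(\tau_v-(C+1)\eta)(1+\delta)D}\,e^{-\eta\ell(\mm(\bt))}.
$$
Here we used $(C+1)\eta<\delta/(4r)\le\tau_v$. The sum of the last factor over all $\bt$ converges and is independent of $D$. Hence
\begin{equation}\label{est2}
\log\|\xi_{\jj}\|_v\le-\tau_v(1+\delta)D+O(\eta D)\qquad(v\in T_0).
\end{equation}

Apply the product formula, using (\ref{est2}) on $T_0$ and (\ref{est1}) elsewhere. In view of (\ref{T0}), division by $D$ gives
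$$
0\le1-(1+\delta)(1-\delta/4)+O(\eta+\sigma)\le-\delta/2+O(\eta+\sigma).
$$
This is false when $\sigma$ and $\eta$ are small in terms of $r$ and $N$.
\end{proof}

\section{Three Further Lemmas}\label{S6}

We will turn the vanishing in Lemma \ref{van} into an approximate multiplicative relation among the coordinates of one block.

\begin{lemma}\label{notpower}
The Laurent polynomial $f$ of (\ref{f}) is not a $p$th power in $\overline{\Q}(Y_1,\dots,Y_q)$.
\end{lemma}

\begin{proof}
Otherwise, by unique factorization, it is the $p$th power of a Laurent polynomial. Since all $\ell(\mm_i)$ are positive, there is $\mathbf z\in\Z^q$ such that the integers $l_i=\mathbf z\cdot\mm_i$ are positive, and $l_i=l_j$ only if $\mm_i=\mm_j$. Substituting $Y_\nu=U^{z_\nu}$, we find that every root of
$$
\prod_i(1-\zeta\theta_iU^{l_i})^{e_i}
$$
has multiplicity divisible by $p$. Suppose that $l_1$, say, is the largest of the $l_i$.

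The group of all roots of unity is divisible and meets $\Gamma$ trivially. So there is a retraction $\pi$ of $\overline{\Q}^{\,*}$ onto this group which is trivial on $\Gamma$. It maps the roots of $1-\zeta\theta_1U^{l_1}$ onto the $l_1$th roots of $\zeta^{-1}$. Choose a root $u$ for which $\pi(u)$ has order $l_1$ times the order of $\zeta$. If $u$ is also a root of the $i$th factor, then $\pi(u)^{l_1-l_i}=1$. Since $0\le l_1-l_i<l_1$, this forces $l_i=l_1$. Then $\mm_i=\mm_1$ and $\theta_i=\theta_1$, so $x_i=x_1$ and $i=1$. Thus $u$ has multiplicity $e_1$, which is not divisible by $p$.
\end{proof}

The next lemma is the form of Faltings' product theorem that we require.

\begin{lemma}\label{product}
Given $r$ and $0<\epsilon<1$, there is an effective $C_2=C_2(r,\epsilon)\geq1$ with the following property. Let at most $r$ variables be divided into blocks $I_1,\dots,I_g$. Let $d_1,\dots,d_g$ be positive integers with $d_\beta\ge C_2d_{\beta+1}$ for $1\le\beta\le g$, where $d_{g+1}=1$. Let $W\ne0$ be a polynomial over $\overline\Q$ of degree at most $d_\beta$ in the block $I_\beta$. Suppose that its partial derivatives of all orders $\jj$ with $\sum_\beta|\jj|_\beta/d_\beta\le\epsilon$ vanish at an algebraic point $y$. Then, for some $\beta$, there is a polynomial $G\ne0$ over $\overline\Q$ in the variables of $I_\beta$ with
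$$
G(y)=0,\qquad\deg G\le C_2,\qquad d_\beta\,h(G)\le C_2\bigl(h(W)+d_1+\dots+d_g\bigr).
$$
\end{lemma}

\begin{proof}
Homogenize $W$ to multidegree $(d_1,\dots,d_g)$. In order to have at least two factors, adjoin a factor $\mathbb P^1$ and multiply by one of its coordinates. The resulting form has index at least $\epsilon$ along $\{y\}\times\mathbb P^1$. By the Corollary to the product theorem in \cite[Section 1]{Ev2}, this line lies in a proper product subvariety $\mathcal Z_1\times\dots\times\mathcal Z_{g+1}$ with
$$
\prod_\beta\deg\mathcal Z_\beta\le C,\qquad\sum_\beta d_\beta\,h(\mathcal Z_\beta)\le C\bigl(h(W)+d_1+\dots+d_g\bigr).
$$
Here $C$ is effective and depends only on $r$ and $\epsilon$. The heights $h(\mathcal Z_\beta)$ are nonnegative and agree with the heights of the Chow forms up to a bounded amount. Necessarily $\mathcal Z_{g+1}=\mathbb P^1$, so $\mathcal Z_\beta$ is a proper subvariety for some $\beta\le g$. Specializing its Chow form, through a linear projection with bounded integer coefficients, gives a nonzero form vanishing on $\mathcal Z_\beta$, of bounded degree and of height $O(h(\mathcal Z_\beta)+1)$. We dehomogenize this form to get $G$.
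\end{proof}

\begin{lemma}\label{short}
There is an effective $C_3=C_3(r,N)\ge1$ with the following property. If $\lambda_{\beta+1}\ge C_3\lambda_\beta$ for all $\beta<g$, then some block $I_\beta$ supports a nonzero integer vector $\nn$ with
$$
|\nn|\ll1,\qquad h(y^{\nn})\ll\eta\lambda_\beta .
$$
\end{lemma}

\begin{proof}
Following Thue, we eliminate $\Phi$ by differentiation. Put $\partial_\nu=Y_\nu\,\partial/\partial Y_\nu$, which acts on series in $Z$ as $(1+Z_\nu)\,\partial/\partial Z_\nu$. Define Laurent polynomials
$$
\Pi=\prod_i(1-\zeta\theta_iY^{\mm_i}),\qquad\Psi_\nu=\Pi\,\frac{\partial_\nu f}{f},\qquad
W_\nu=p\,\Pi\,(B\,\partial_\nu A-A\,\partial_\nu B)-\Psi_\nu AB .
$$
Then $W_\nu/(\Pi AB)$ is the logarithmic derivative of $A^p/(B^pf)$ with respect to $\partial_\nu$. This function is nonconstant by Lemma \ref{notpower}, so $W_\nu\ne0$ for some $\nu$. By (\ref{f}), we have $p\,\Pi^*\partial_\nu\Phi^*=\Psi_\nu^*\Phi^*$, and therefore
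$$
W_\nu^*=p\,\Pi^*(B^*\partial_\nu R-R\,\partial_\nu B^*)-\Psi_\nu^*B^*R .
$$
Differentiation lowers weights by at most $\lambda_g$. For large $D$, Lemma \ref{van} thus shows that $W_\nu^*$ has no term of weight at most $\sigma D/2$.

The factors $\Pi$ and $\Psi_\nu$ are independent of $D$. By (\ref{m2}) and Lemma \ref{pade}(ii), multiplying $W_\nu$ by a monomial gives a polynomial $W$ with $h(W)\ll\eta D$, whose degree in the block $I_\beta$ is at most
$$
d_\beta=\lceil C_1D/\lambda_\beta\rceil,\qquad1\le C_1\ll1 .
$$
Put $\epsilon=\sigma/(4C_1)$. If $\sum|\jj|_\beta/d_\beta\le\epsilon$, then $\jj$ has weight at most $\sigma D/2$, so the corresponding derivative of $W$ vanishes at $y$. With $C_3=2C_2(r,\epsilon)$, Lemma \ref{product} applies for large $D$. Since $d_1+\dots+d_g\ll\eta D$, it yields a polynomial $G\neq0$ in one block $I_\beta$ with
$$
G(y)=0,\qquad\deg G\ll1,\qquad h(G)\ll\eta\lambda_\beta .
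$$

Let $G$ have $L$ nonzero terms, with coefficients $G_1,\dots,G_L$. Then $2\le L\ll1$. Fix $v\in T_0$. Among the differences of two distinct exponent vectors of $G$, let $\nn$ minimize $\bigl|\log\|y^{\nn}\|_v\bigr|$. Let $v'$ be a place above $v$ of the field $F(G_1,\dots,G_L)$. Since $G(y)=0$, the two largest terms of $G(y)$ at $v'$ differ in size by a factor of at most $\max(1,\|L\|_{v'})$. By the minimality of $\nn$,
$$
\bigl|\log\|y^{\nn}\|_{v'}\bigr|\le\log^+\|L\|_{v'}+\sum_{i,j}\bigl|\log\|G_i/G_j\|_{v'}\bigr| .
$$
Summing over $v'\mid v$, we get
$$
\bigl|\log\|y^{\nn}\|_v\bigr|\le\log L+2L^2h(G)\ll\eta\lambda_\beta .
$$
Also $\Delta(y^{\nn})\ll\eta\lambda_\beta$ by (\ref{c2}). As $\tau_v\gg1$, it follows that $|\ell(y^{\nn})|\ll\eta\lambda_\beta$, and (\ref{hl}) completes the proof.
\end{proof}

\section{The Proof of Proposition \ref{P}}\label{S7}

We claim that for each $N\geq1$ there are effective $N'=N'(r,N)\ge N$ and $\eta_0(r,N)>0$ such that a system of type $(N,\eta)$ with $\eta\le\eta_0$ gives rise to a shorter system of type $(N',N'\eta)$.

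If $\lambda_{\beta+1}<C_3\lambda_\beta$ for some $\beta$, unite $I_\beta$ and $I_{\beta+1}$ and give the union the scale $\lambda_{\beta+1}$. The result is a shorter system of type $(C_3N,\eta)$.

Otherwise let $\beta$ and $\nn$ be as in Lemma \ref{short}. Dividing $\nn$ by the greatest common divisor of its entries, we may assume that it is primitive. Extend $\nn_1=\nn$ to a basis $\nn_1,\dots,\nn_l$ of $\Z^{I_\beta}$. Since $|\nn|\ll1$, this can be done so that the change of basis and its inverse have entries $O(1)$. For $\beta(i)=\beta$, write $\mm_i=\sum_jz_{ij}\nn_j$. Then
$$
x_i=\theta_i'\prod_{j=2}^l(y^{\nn_j})^{z_{ij}},\qquad\theta_i'=\theta_i\,(y^{\nn})^{z_{i1}},
$$
where
$$
|z_{ij}|\ll1,\qquad h(\theta_i')\ll\eta\lambda_\beta,\qquad\Delta(y^{\nn_j})\ll\eta\lambda_\beta .
$$
If $l=1$, then $N^{-1}\lambda_\beta\le\ell(x_i)\le h(\theta_i')\ll\eta\lambda_\beta$, which is impossible for small $\eta$. So $l\ge2$, and we may replace the $l$ coordinates of this block by $y^{\nn_2},\dots,y^{\nn_l}$. This proves the claim.

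Now set $N_0=1$ and $N_{j+1}=N'(r,N_j)$. Choose $\eta(r)<\delta/(8r)$ so small that
$$
N_0N_1\cdots N_j\,\eta(r)\le\eta_0(r,N_j)\qquad(0\le j\le2r).
$$
The system of type $(1,\eta(r))$ from Section \ref{S3} has length at most $2r$, and it can be shortened $2r$ times. Since lengths are positive, this is a contradiction. \qed

\section{The Proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}}\label{S8}

\begin{proof}[Proof of Theorem \ref{T2}(i)]
Let $r=\omega(c)+3$ and $K\ge1+2/\eta(r)$, and let $p$ be a prime dividing $n$. Suppose that there are $r$ solutions with $aX^{2n}>(n|c|)^K$. We use the notation of Section \ref{S2}.

If $ab$ were a square, $\alpha_i^2$ and $\bar\alpha_i^2$ would be positive integers with product $c^2$. This is impossible, as $\alpha_i^2>aX_i^{2n}>c^2$. Hence $F=\Q(\sqrt{ab})$ is a real quadratic field. Take the profile equal to $1$ at the given real place of $F$ and to $-1$ at the other, and let $\Gamma$ be the group of positive elements of $F$.

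The conjugate of $x_i$ is $1/x_i$, so the archimedean places contribute nothing to $\Delta(x_i)$. Both $cx_i$ and $c/x_i$ are algebraic integers, so the finite places contribute at most $\log|c|$. Thus
$$
\Delta(x_i)+\log p\le\log(n|c|),\qquad\ell(x_i)=\frac12\log\frac{\alpha_i^2}{|c|}>\frac{K-1}2\log(n|c|),
$$
and (\ref{hyp}) holds. By Proposition \ref{P}, the $r$ numbers $1-\zeta x_i$ are linearly independent in $F^*/F^{*p}$.

On the other hand, $\alpha_1/\alpha_i$ belongs to the group of positive elements of norm $1$ that are units outside $c$. Such an element has opposite valuations at conjugate primes, so this group is free of rank at most $\omega(c)+1$. By (\ref{quot}), the $1-\zeta x_i$ span a space of dimension at most $\omega(c)+2<r$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that $c=\pm1$ and that there are three solutions, with $X_1<X_2<X_3$. Implied constants are now absolute. By Theorem \ref{T2}(i), we have $aX_1^{2n}\le n^K$ with $K$ absolute. Hence $a,b\le n^K+1$ and $\log\alpha_1\ll\log n$, and it remains to bound $n$.

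Since $\alpha_1^2>1$ is a unit, $\Q(\sqrt{ab})$ is a real quadratic field whose fundamental unit $\varepsilon>1$ satisfies $\varepsilon\le\alpha_1^2$. The number $\alpha_2/\alpha_1>1$ is also a unit of this field. Write it as $\varepsilon^{nk_1+k_0}$ with $k_1\ge0$ and $0\le k_0<n$. By (\ref{one}),
$$
1+\frac{c}{\alpha_2^2}=\kappa\,\varepsilon^{-k_0}z^n,\qquad\text{where}\quad\kappa=\frac{2\sqrt a}{\alpha_1},\quad z=X_2\,\varepsilon^{-k_1}.
$$
We have $h(\kappa),h(\varepsilon)\ll\log n$. From $\varepsilon^{nk_1}\le\alpha_2/\alpha_1\le3X_2^n$ and $X_2\ge2$ we get $h(z)\ll\log X_2$. The linear form
$$
\Lambda=\log\kappa-k_0\log\varepsilon+n\log z
$$
satisfies $0<|\Lambda|\le2X_2^{-2n}$.

By the theorem of Baker and W\"ustholz \cite{BaW}, a nonzero linear form in the logarithms of three positive elements of a real quadratic field, with integer coefficients of absolute value at most $n$, has absolute value at least $\exp(-CH_1H_2H_3\log n)$. Here $C$ is an effective absolute constant, and $H_1,H_2,H_3\ge1$ are bounds for the three heights. Therefore
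$$
n\log X_2\ll(\log n)^3\log X_2,
$$
and $n$ is effectively bounded.
\end{proof}

To deduce Corollary \ref{C1}, let $d=\gcd(m,n)$. If $d\ge3$, apply Bennett's theorem \cite{Be} with exponent $d$. If $d=2$ and $m>n$, apply Theorem \ref{T1} to $aX^m-b(Y^{n/2})^2=1$. If $d=2$ and $m<n$, apply it to $bY^n-a(X^{m/2})^2=-1$.

\begin{proof}[Proof of Theorem \ref{T3}]
We may replace $n$ by a prime divisor $p$. Here ``bounded'' means effectively bounded in terms of $s$. Since $[F:\Q]\le2s$, the number of roots of unity in $F$ is bounded. Write $\mathcal O_S^*$ as the direct product of their group and a torsion-free group $\Gamma$. Put $r=2s+2$ and $\eta=\eta(r)$. Call a solution $u$ \emph{large} if $h(u)>8\eta^{-1}\log p$, and \emph{small} otherwise.

For a large solution, the vector $(-\log\|u\|_v/h(u))_{v\in S}$ is a profile lying in $[-1,1]^S$. Following Mahler, we divide this cube into a bounded number of cells, each of diameter at most $\eta/8$ for the sum norm. Suppose that $r$ large solutions $u_i=\zeta x_i$, with $x_i\in\Gamma$, share the same root of unity $\zeta$ and the same cell. With respect to the profile of $u_1$, we have
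$$
|\ell(x_i)-h(x_i)|\le\frac\eta8h(x_i),\qquad\Delta(x_i)\le\frac{3\eta}8h(x_i),\qquad\log p<\frac\eta8h(x_i).
$$
So (\ref{hyp}) holds. The numbers $1-u_i$ span a subspace of $F^*/F^{*p}$ of dimension at most $s+1$. Hence $\dim V\ge s+1>|T|$, contrary to Proposition \ref{P}. The number of large solutions is therefore bounded.

If $u$ is a small solution and $v\notin S$, then
$$
0\le\ord_v(1-u)\le\frac{2s}{\log2}\,h(1-u)\le\frac{2s}{\log2}\,(8\eta^{-1}+1)\log p .
$$
The right-hand side is less than $p$ unless $p$ is bounded. If $p$ is bounded, the small solutions have bounded degree and height, and so their number is bounded. Otherwise the congruence $\ord_v(1-u)\equiv\ord_v\kappa\pmod p$ determines $\ord_v(1-u)$ for every $v\notin S$. Fixing one small solution $u_1$, we see that each small solution satisfies
$$
u+(1-u_1)u'=1
$$
for some $u'\in\mathcal O_S^*$. By Evertse's theorem \cite{Ev1}, this equation has at most $3\cdot7^{[F:\Q]+2s}$ solutions in $S$-units $u,u'$.
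\end{proof}

For Theorem \ref{T2}(ii), take $F=\Q(\sqrt{ab})$ and let $S$ consist of the archimedean places and those dividing $c$, so that $s\le2\omega(c)+2$. Distinct solutions give distinct $S$-units $u_i=\zeta x_i$. By (\ref{quot}), Theorem \ref{T3} applies with $\kappa=1-u_1$, and we enlarge $K$ accordingly.

For Corollary \ref{C2}, take $F=\Q(\mu_1)$ and let $S$ consist of the archimedean places and those dividing $Q$. The numbers $u=(\mu_2/\mu_1)^k$ are distinct $S$-units, and Theorem \ref{T3} applies with $\kappa(\mu_1-\mu_2)$ in place of $\kappa$.

\begin{thebibliography}{99}

\bibitem{Ak} S. Akhtari, The Diophantine equation $aX^4-bY^2=1$, \emph{J. Reine Angew. Math.} 630 (2009), 33--57.

\bibitem{Ak2} S. Akhtari, Integral points on a certain family of elliptic curves, arXiv:1504.00710.

\bibitem{BaW} A. Baker and G. W\"ustholz, Logarithmic forms and group varieties, \emph{J. Reine Angew. Math.} 442 (1993), 19--62.

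\bibitem{Be} M. A. Bennett, Rational approximation to algebraic numbers of small height: the Diophantine equation $|ax^n-by^n|=1$, \emph{J. Reine Angew. Math.} 535 (2001), 1--49.

\bibitem{BW} M. A. Bennett and P. G. Walsh, The Diophantine equation $b^2X^4-dY^2=1$, \emph{Proc. Amer. Math. Soc.} 127 (1999), 3481--3491.

\bibitem{Bo} E. Bombieri, On Weil's ``th\'eor\`eme de d\'ecomposition'', \emph{Amer. J. Math.} 105 (1983), 295--308.

\bibitem{BV} E. Bombieri and J. Vaaler, On Siegel's lemma, \emph{Invent. Math.} 73 (1983), 11--32.

\bibitem{CZ} P. Corvaja and U. Zannier, $S$-unit points on analytic hypersurfaces, \emph{Ann. Sci. \'Ecole Norm. Sup.} (4) 38 (2005), 76--92.

\bibitem{Ev1} J.-H. Evertse, On equations in $S$-units and the Thue--Mahler equation, \emph{Invent. Math.} 75 (1984), 561--584.

\bibitem{Ev2} J.-H. Evertse, An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma, \emph{Acta Arith.} 73 (1995), 215--248.

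\bibitem{Fa} G. Faltings, Diophantine approximation on abelian varieties, \emph{Ann. of Math.} (2) 133 (1991), 549--576.

\bibitem{Gh} Y. Gheisari, Uniform index obstructions for perfect powers in norm-one Lehmer sequences, arXiv:2612.40041.

\bibitem{Lj1} W. Ljunggren, Einige Eigenschaften der Einheiten reeller quadratischer und rein-biquadratischer Zahlk\"orper, \emph{Skr. Norske Vid.-Akad. Oslo} I (1936), no. 12.

\bibitem{Lj2} W. Ljunggren, \"Uber die unbestimmte Gleichung $Ax^2-By^4=C$, \emph{Arch. Math. Naturvid.} 41 (1938), no. 10.

\bibitem{Pe} A. Peth\H{o}, Perfect powers in second order linear recurrences, \emph{J. Number Theory} 15 (1982), 5--13.

\bibitem{SS} T. N. Shorey and C. L. Stewart, On the Diophantine equation $ax^{2t}+bx^ty+cy^2=d$ and pure powers in recurrence sequences, \emph{Math. Scand.} 52 (1983), 24--36.

\bibitem{Wa} P. G. Walsh, On the number of large integer points on elliptic curves, \emph{Acta Arith.} 138 (2009), 317--327.

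\bibitem{Wa2} P. G. Walsh, On an elementary method for solving $Ax^4-By^2=1$, arXiv:2603.05809.

\end{thebibliography}

\end{document}
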